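\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmA}{Main Theorem A}
\newtheorem*{thmB}{Main Theorem B}
\newtheorem*{thmC}{Main Theorem C}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\h}{\mathfrak h}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
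\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hol}{hol}

\begin{document}

\title[Spectral gaps at prescribed energies]{Spectral gaps at prescribed energies for coverings of graphs and manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the energies at which a uniform spectral gap can be opened by passing to finite coverings of a fixed space. Let $X$ be a compact discrete graph, metric graph or Riemannian manifold whose fundamental group maps onto the free group of rank two. We show that a finite set of energies lies in common gaps of infinitely many finite coverings of $X$ if and only if it contains no eigenvalue of $X$. The geometry is not perturbed, and there are no exceptional energies. The result applies to every closed hyperbolic surface and to a finite covering of every closed hyperbolic $3$-manifold. The proof does not use self-adjointness, and it also gives resonance-free discs around prescribed points for towers of Schottky surfaces.
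\end{abstract}

\maketitle

\section{Introduction}

A covering of a compact space is a model for a medium assembled from identical cells. The spectrum of its Laplacian contains the energies at which waves can exist in the medium, and an open interval disjoint from the spectrum is called a \emph{spectral gap}. It is a basic problem to decide where gaps can occur.

The usual way to obtain gaps is to design the cell. Lled\'o and Post~\cite{LP1} enclose the spectrum of a covering graph in intervals bounded by the Kirchhoff and Dirichlet eigenvalues of a fundamental domain. Their gaps are common to all residually finite coverings with that domain, and they expect many gaps when neighbouring cells are weakly coupled. On manifolds, weak coupling is produced by deforming the metric~\cite{Post,LP2,Khr,ST}. This is not possible if the local geometry is prescribed.

Koll\'ar and Sarnak~\cite{KS} studied the problem with prescribed local geometry. They call a number \emph{gapped} for a class of compact spaces if a fixed neighbourhood of it is free of eigenvalues for arbitrarily large members of the class. They prove that every point of $[-3,3)$ is gapped for cubic graphs, and Mim~\cite{Mim} has extended this to all degrees. Both proofs use special graphs and substitution rules. Locally symmetric spaces of higher rank behave in the opposite way, by~\cite{ABB}. For closed hyperbolic surfaces, Koll\'ar and Sarnak ask whether all, or any, of the points in $[1/4,\infty)$ are gapped. The constructions for hyperbolic manifolds known to us concern the bottom of the spectrum: see~\cite{HM} for functions, \cite{AG} for spinors and~\cite{AAGLZ} for coexact $1$-forms.

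In this article the base space is arbitrary and fixed, and only the covering varies. There is one evident obstruction, since the eigenvalues of the base are eigenvalues of each finite covering. We prove that there is no other.

\subsection*{The basic idea of the invisible junction}
Fix an energy $\lambda$ which is not an eigenvalue of the base. An infinite cyclic covering is a waveguide carrying finitely many modes of energy $\lambda$. We close a long piece of it into a ring which is not in resonance with $\lambda$. A disjoint union of such rings has a gap at $\lambda$, and the problem is to connect the rings without losing the gap.

Since the fundamental group is large, there is a cycle in the waveguide along which $p$ parallel strands can be permuted cyclically. This \emph{junction} connects the strands, and it acts on their modes by an invertible matrix $J$. There is no reason for $J$ to be close to the identity. However, $n$ junctions in series act by $J^n$, and the identity lies in the \emph{Zariski closure} of $\{J,J^2,\dots\}$. In this algebraic sense there is an invisible junction, and a chain of rings joined by invisible junctions has a gap. Now a gap means that a transfer matrix has no eigenvalue of modulus one. If the Zariski closure of a semigroup contains a matrix with this property, then so does the semigroup itself. Hence some chain of actual junctions has a gap.

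\subsection*{Main results}
Denote by $F$ the free group on two generators $s_1,s_2$. By a \emph{compact space} we mean a finite weighted discrete graph, a compact metric graph with Kirchhoff conditions, or a closed Riemannian manifold. It is always assumed to be connected, and $\Delta_X$ denotes its Laplacian.

\begin{thmA}
Let $X$ be a compact space such that $\pi_1(X)$ maps onto $F$, and let $\Lambda\subset\R$ be finite. Then the following assertions are equivalent:
\begin{enumerate}
\item $\Lambda\cap\sigma(\Delta_X)=\emptyset$.
\item There are $\delta>0$ and connected finite coverings $X_n\to X$ of unbounded degree with $\dist(\Lambda,\sigma(\Delta_{X_n}))\ge\delta$ for all $n$.
\item There are $\delta>0$, a finite covering $X'\to X$ and a connected normal covering $X''\to X'$ with covering group $F$, such that
\[
\dist(\Lambda,\sigma(\Delta_Y))\ge\delta
\]
for every intermediate covering $X''\to Y\to X'$.
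\end{enumerate}
On a manifold, $\Delta_X$ may be any self-adjoint elliptic differential operator of positive order on a Hermitian vector bundle.
\end{thmA}

The third assertion has the same form as the conclusion of the bracketing method: one fundamental domain produces gaps for a whole family of coverings, finite or infinite, amenable or not. Here the domain is made of copies of the given cell, and the gaps lie where we wish. For coverings of a given hyperbolic surface, the equivalence of the first two assertions is a complete answer to the question of Koll\'ar and Sarnak.

The theorem follows from a statement about the free group. A \emph{pencil} is a finite formal sum $A=\sum_{\gamma\in F}A_\gamma\gamma$ of bounded operators on a Hilbert space $\h$, such that $A_1-1$ and all $A_\gamma$ with $\gamma\ne1$ are of trace class. For example, each square matrix over $\C[F]$ is a pencil. For a representation $\pi$ of $F$ we set $A(\pi):=\sum_\gamma A_\gamma\otimes\pi(\gamma)$.

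\begin{thmB}
Let $A$ be a pencil such that $\sum_\gamma A_\gamma$ is invertible. Then there are a subgroup $\Gamma\le F$ of finite index, an epimorphism $\varpi\colon\Gamma\to F$ and a constant $c$ with the following property. For every unitary representation $\rho$ of $F$, the operator $A(\Ind_\Gamma^F(\rho\circ\varpi))$ is invertible and its inverse has norm at most $c$.
\end{thmB}

No symmetry of $A$ is required, so we can also treat complex energies.

\begin{thmC}
Let $X$ be a non-elementary Schottky surface, and let $\Lambda\subset\C$ be a finite set on which its Selberg zeta function does not vanish. Then there are a neighbourhood of $\Lambda$ and an infinite tower of connected finite coverings of $X$, none of which has a resonance in this neighbourhood.
\end{thmC}

Let us name the ideas taken from elsewhere. Cyclic coverings were used to find gaps in~\cite{KS}. Joining two coverings by switching an edge appears in the work of Alon and Wei~\cite{AW} and of Magee~\cite{Mag} on extreme eigenvalues. The principle that spectral properties descend from the Zariski closure to a semigroup goes back to Gol'dsheid and Margulis~\cite{GM} and Benoist~\cite{Ben}; we include a proof of the version that we need.

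\subsection*{Structure of the article}
Section~\ref{sec:pencil} replaces Laplacians by pencils. In Section~\ref{sec:net} we introduce waveguides and networks, and show that a network with long segments is governed by a finite determinant. Section~\ref{sec:jordan} removes the difficulty caused by multiple modes. Sections~\ref{sec:semi} and~\ref{sec:chain} contain the algebraic core of the argument. The Main Theorems are proved in Section~\ref{sec:cov}, and examples follow in Section~\ref{sec:ex}.

\section{Pencils and coverings}\label{sec:pencil}

A set $\Omega$ with a right action of $F$ is viewed as a \emph{Schreier graph}, with an edge from $x$ to $xs_i$ for $x\in\Omega$ and $i=1,2$. Suppose that the edges are labelled by elements of a group $\Phi$. Let $\hol(x,\gamma)\in\Phi$ be the product of the labels along the path spelled by $\gamma$ from $x$, where an edge traversed backwards contributes the inverse of its label. For a representation $\rho$ of $\Phi$ we define the \emph{twisted operator}
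\[
(A_{\Omega,\rho}\psi)(x):=\sum_\gamma\bigl(A_\gamma\otimes\rho(\hol(x,\gamma))\bigr)\psi(x\gamma).
\]
Without labels we write $A_\Omega$; this is $A(\pi)$ for the permutation representation on $\ell^2(\Omega)$. Let $\Omega$ be finite and connected, let $\Gamma_0$ be the stabiliser of a vertex $x_0$, and let $\rho$ be unitary. Then $\hol(x_0,\cdot)$ is a homomorphism on $\Gamma_0$, and
\begin{equation}\label{eq:ind}
A_{\Omega,\rho}\cong A\bigl(\Ind_{\Gamma_0}^F(\rho\circ\hol)\bigr).
\end{equation}

Let $X$ be as in Main Theorem~A and let $\wt X\to X$ be the normal covering with group $F$. For a subgroup $K\le F$ set $X_K:=K\backslash\wt X$.

\begin{proposition}\label{prp:red}
Let $\lambda\in\R\setminus\sigma(\Delta_X)$. There are a pencil $A$, with $\sum_\gamma A_\gamma$ invertible, and a constant $c$ such that the following holds for all $K\le F$. If $A_{K\backslash F}$ is invertible, then $\lambda\notin\sigma(\Delta_{X_K})$ and
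\[
\|(\Delta_{X_K}-\lambda)^{-1}\|\le c\bigl(1+\|A_{K\backslash F}^{-1}\|\bigr).
\]
\end{proposition}

\begin{proof}
For a discrete graph, $\Delta_{\wt X}-\lambda$ is itself a matrix over $\C[F]$.

For a metric graph, subdivide the edges until $\lambda$ lies below the Dirichlet spectrum of each edge. The form domain of $\Delta_{X_K}$ is the direct sum of the functions vanishing at all vertices and the functions solving $-f''=\lambda f$ on all edges. The summands are orthogonal for the form of $\Delta_{X_K}-\lambda$. This form is coercive on the first summand. On the second it is given, in terms of the vertex values, by $A_{K\backslash F}$ for a matrix $A$ over $\C[F]$. All constants are independent of $K$, and a null vector of $\sum_\gamma A_\gamma$ would give an eigenfunction on $X$.

Now let $X$ be a manifold. The kernel $r$ of $(\Delta_X-\lambda)^{-1}$ is smooth off the diagonal, and we lift it to $\wt X\times\wt X$. Let $\chi_0$ be an $F$-invariant cut-off which equals $1$ near the diagonal of $\wt X$ and is supported in a thin neighbourhood of it. Let $\chi\in C_c^\infty(\wt X)$ satisfy $\sum_\gamma\chi(\gamma x)=1$, and set
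\[
\omega(x,y):=\chi_0(x,y)+\Bigl(1-\sum_\gamma\chi_0(x,\gamma y)\Bigr)\sum_\gamma\chi(\gamma x)\chi(\gamma y).
\]
Then $\omega$ is invariant and compactly supported modulo $F$, and $\sum_\gamma\omega(x,\gamma y)=1$. Moreover $\omega=1$ near the diagonal and $\omega=0$ near the points $(x,\gamma x)$ with $\gamma\neq1$.

The kernel $\omega r$ defines an invariant, properly supported pseudodifferential operator $Q$, and $(\Delta-\lambda)Q=1+L$, where $L$ has the smooth kernel $[\Delta_x,\omega]r$. Both operators descend to each $X_K$. There $Q$ maps $L^2$ into the domain of $\Delta$, and its norm on $L^2$ is bounded independently of $K$. On $X$ the operator $Q$ is the resolvent, so $L$ descends to $0$.

Let $\h$ be the $L^2$-space of a relatively compact fundamental domain, and let $L_\gamma$ be the trace class operator on $\h$ with kernel $L(x,\gamma y)$. Then $A:=1+\sum_\gamma L_\gamma\gamma$ is a pencil with $\sum_\gamma A_\gamma=1$, and $A_{K\backslash F}$ is the operator $1+L$ on $X_K$. If it is invertible, then $Q(1+L)^{-1}$ is a right inverse of the self-adjoint operator $\Delta_{X_K}-\lambda$, hence its inverse.
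\end{proof}

From now on $A$ is a fixed pencil such that $\sum_\gamma A_\gamma$ is invertible.

\section{Waveguides and networks}\label{sec:net}

\subsection{Waveguides and their modes}
Let $\Omega$ be a finite Schreier graph with a labelling $\varphi$ by integers. Twisting by $z^\varphi$, $z\in\C\setminus\{0\}$, gives a Laurent polynomial $a(z)=\sum_ja_jz^j$ of operators on $H:=\h^\Omega$. Since $a(z)-1$ is of trace class, the Fredholm determinant $d(z):=\det a(z)$ is holomorphic.

\begin{definition}
We call $(\Omega,\varphi)$ a \emph{waveguide} if $\Omega$ is connected, some closed path has non-zero total label, and $d(1)\ne0$. Its \emph{number of modes} $u$ is the number of zeros of $d$ on the unit circle, counted with multiplicity.
\end{definition}

The graph with one vertex, with the labels $1$ and $0$ on its two loops, is a waveguide. Our goal is to find a waveguide without modes.

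Let $\wt\Omega=\Z\times\Omega$ be the covering defined by $\varphi$, and call $\{m\}\times\Omega$ its $m$-th \emph{cell}. Let $r_0\ge1$ bound the length of all $\gamma$ with $A_\gamma\ne0$. We call the waveguide \emph{prepared} if $\wt\Omega$ is connected, $|\varphi|\le1$, and an edge $\varepsilon$ of $\wt\Omega$ has been chosen such that the cell $0$ contains a simple cycle through $\varepsilon$ as well as all paths of length at most $r_0$ through $\varepsilon$. In this case $\wt\Omega$ remains connected when all translates of $\varepsilon$ are removed.

\begin{lemma}\label{lem:prep}
For every waveguide there is a prepared one with at most as many modes.
\end{lemma}

\begin{proof}
If the total labels of closed paths form the group $k\Z$, then $\varphi=k\varphi'$ up to a coboundary, and $d(z)=d'(z^k)$ for the determinant $d'$ of $\varphi'$. So we may assume $k=1$, which means that $\wt\Omega$ is connected. Its fundamental group is the kernel of a map from a non-abelian free group to $\Z$. Hence $\wt\Omega$ contains a simple cycle, on which we choose $\varepsilon$.

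Now merge blocks of $q$ consecutive cells into single cells, with $\varepsilon$ in the middle of its block. For large $q$ the geometric conditions hold. The new determinant is $\prod_{w^q=z}d(w)$, which has the same number of zeros on the unit circle. It does not vanish at $z=1$ if $q$ is a large prime, because $d(1)\neq0$ and $d$ has only finitely many zeros on the circle.
\end{proof}

Fix a prepared waveguide with $u$ modes.

\begin{lemma}\label{lem:real}
There are $\theta\in(0,1)$, a vector space $U$ of dimension $u$, a matrix $Z\in\GL(U)$ with eigenvalues of modulus one, and bounded maps $B\colon H\to U$, $C\colon U\to H$ such that
\begin{equation}\label{eq:real}
a(z)^{-1}=G(z)+C(z-Z)^{-1}B,\qquad d(z)=d_0(z)\det(z-Z).
\end{equation}
Here $G(z)=\sum_jG_jz^j$ and $d_0$ are holomorphic near the annulus $\theta\le|z|\le\theta^{-1}$, and $d_0$ has no zeros there. In particular, $1$ is not an eigenvalue of $Z$.
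\end{lemma}

\begin{proof}
We use the local factorisation of Gohberg and Sigal~\cite{GS}. Near a zero $z_0$ of $d$ one has
\[
a(z)=E_1(z)\Bigl(\Pi_0+\sum_{i\ge1}(z-z_0)^{k_i}\Pi_i\Bigr)E_2(z).
\]
Here $E_1,E_2$ are holomorphic and invertible, the $\Pi_i$ are finitely many disjoint projections with sum $1$, those with $i\ge1$ have rank one, and $\sum k_i$ is the order of the zero. So the principal part of $a^{-1}$ at $z_0$ is a sum of principal parts of functions $(z-z_0)^{-k}v(z)w(z)$, with a holomorphic vector $v$ and covector $w$. In terms of Taylor coefficients, such a principal part equals
\[
(v_0,\dots,v_{k-1})\,(z-Z_k)^{-1}\,(w_{k-1},\dots,w_0)^{\mathsf T},
\]
where $Z_k$ is the Jordan block of size $k$ with eigenvalue $z_0$. Take the direct sum over all blocks and all zeros on the unit circle.
\end{proof}

Twisting the single edge $\varepsilon$ by a number $t$ changes $A_{\wt\Omega}$ by an operator $V(t)$ acting within the cell $0$. It is a Laurent polynomial in $t$ with trace class coefficients, and $V(1)=0$. Set
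\[
T(t):=1-Z^{-1}B\,(1+V(t)G_0)^{-1}V(t)\,C .
\]
The functions $\det(1+V(t)G_0)$ and $\det T(t)$ are meromorphic on $\C\setminus\{0\}$ and equal $1$ at $t=1$. We can therefore fix a prime $p\ge3$ such that
\begin{equation}\label{eq:p}
1+V(t)G_0\quad\text{and}\quad T(t)\quad\text{are invertible whenever }t^p=1.
\end{equation}
Substituting the cyclic shift $\sigma$ of $\C^p$ for $t$, we obtain the \emph{junction matrix}
\[
J:=T(\sigma)\in\GL(U\otimes\C^p).
\]

\subsection{Networks}
\begin{definition}
A \emph{network} $\cN$ is a finite set $\cV$ of junctions together with a permutation $e\mapsto e^+$ of $\cE:=\cV\times\Z/p\Z$. We regard $e=(v,i)$ both as a port of $v$ and as the segment leading from this port to the port $e^+$. This defines a directed graph with vertices $\cV$ and edges $\cE$. A \emph{flux} is a vector $k\in\Z^\cE$ with non-zero sum along some closed path of this graph.
\end{definition}

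For a family $P=(P_e)_{e\in\cE}$ of endomorphisms of $U$ we define operators on $U^\cE$ by $(\mathbf P\xi)(e^+)=P_e\xi(e)$ and $\mathbf J=\bigoplus_{v}J$, and we set
\[
D_\cN(P):=\det(1-\mathbf P\mathbf J).
\]

Given a connected network, a flux $k$ and large lengths $\ell_e\in\mathbb N$, we construct a labelled Schreier graph $\Omega(\ell)$. Its cells are the pairs $(e,m)$ with $0\le m<\ell_e$. The successor of $(e,m)$ is $(e,m+1)$, except that the last cell of $e$ is followed by $(e^+,0)$. On each cycle of $n$ cells we place a copy of the \emph{ring} $\wt\Omega/n\Z$. The cells $(e,0)$ are called \emph{marked}. We redirect the copy of $\varepsilon$ starting in the marked cell of $(v,i)$ so that it ends in the marked cell of $(v,i+1)$. Finally, passing from the last cell of $e$ to the next cell carries the label $-k_e$, and all other labels are $0$.

\begin{proposition}\label{prp:long}
The graph $\Omega(\ell)$ is connected and has a closed path with non-zero total label. If $\min\ell$ is large, then its determinant satisfies
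\[
d_\ell(z)=E_\ell(z)\Bigl(D_\cN\bigl((z^{k_e}Z^{\ell_e})_e\bigr)+O\bigl((\max\ell)^c\,\theta^{\min\ell/2}\bigr)\Bigr)
\]
uniformly for $1/2\le|z|\le2$, where $E_\ell$ is holomorphic without zeros. The constants do not depend on $\ell$.
\end{proposition}

\begin{proof}
Each ring remains connected without its copies of $\varepsilon$. Fix a vertex of $\Omega$ and consider its copies in the marked cells. The copies belonging to $e$ and $e^+$ are joined by a path in the ring of total label $-k_e$. The copies belonging to $(v,i)$ and $(v,i+1)$ are joined, through the redirected edge, by a path of total label $0$. This proves the first statement.

We replace $z^{k_e}$ by independent variables $y_e$ in a fixed compact annulus. Let $S$ be the weighted shift on the set of cells: $(S\psi)(c)$ is the value of $\psi$ at the successor of $c$, multiplied by $y_e^{-1}$ if $c$ is the last cell of $e$. Let $\iota$ be the inclusion of the marked cells and $\mathbf V:=\bigoplus_vV(\sigma)$. Since the waveguide is prepared, the twisted operator on $\Omega(\ell)$ is $a(S)+\iota\mathbf V\iota^*$.

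We have $\|S^j\|\le c^{1+|j|/\min\ell}$, so the spectrum of $S$ lies in the annulus of Lemma~\ref{lem:real}. Also $\iota^*S^j\iota=0$ for $0<|j|<\min\ell$, and $\|G_j\|=O(\theta^{|j|})$. Hence
\[
Q:=1+\mathbf V\iota^*G(S)\iota=1+\mathbf VG_0+O(\theta^{\min\ell/2}),
\]
and $Q$ is invertible by~\eqref{eq:p}.

Put $P_e:=y_eZ^{\ell_e}$, and assume first that $S$ and $Z$ have no common eigenvalue, which holds for a dense set of $y$. If $(S-Z)\xi=\iota f$, then the values of $\xi$ at the marked cells satisfy $\xi(e^+)=P_e(\xi(e)+Z^{-1}f(e))$. Therefore
\[
\iota^*(S-Z)^{-1}\iota=(1-\mathbf P)^{-1}\mathbf PZ^{-1}.
\]
Computing ring by ring, we also find $\det(S-Z)=(\det S)^u\det(1-\mathbf P)$. By~\eqref{eq:real} and the identity $\det(1+XY)=\det(1+YX)$,
\begin{align*}
\det(a(S)+\iota\mathbf V\iota^*)
&=\det a(S)\,\det\bigl(Q+\mathbf VC(1-\mathbf P)^{-1}\mathbf PZ^{-1}B\bigr)\\
&=\det d_0(S)\,(\det S)^u\,\det Q\;\det(1-\mathbf P\mathbf J'),
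\end{align*}
where $\mathbf J':=1-Z^{-1}BQ^{-1}\mathbf VC=\mathbf J+O(\theta^{\min\ell/2})$. By continuity the resulting formula holds for all $y$. The first three factors are holomorphic without zeros. Since $\|\mathbf P\|$ grows at most polynomially in $\max\ell$, the claim follows.
\end{proof}

\section{Waveguides with the least number of modes}\label{sec:jordan}

We now assume that our prepared waveguide has the least number $u$ of modes among \emph{all} waveguides. This is possible by Lemma~\ref{lem:prep}. We suppose that $u>0$ and aim at a contradiction.

Write $Z=R\exp N$, where $R$ is diagonalisable, $N$ is nilpotent and $RN=NR$. The closure $\T$ of $\{R^j: j\in\Z\}$ is a compact group. For each non-empty open subset of $\T$, the integers $j$ for which $R^j$ lies in this subset have bounded gaps. So long segments can imitate short ones, provided that the growing factor $\exp(jN)$ does no harm. This is guaranteed by minimality.

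\begin{lemma}\label{lem:jordan}
For every network $\cN$ and every $\kappa\in\T^\cE$, the polynomial
\[
s\longmapsto D_\cN\bigl((\kappa_e\exp(s_eN))_e\bigr),\qquad s\in\C^\cE,
\]
is constant.
\end{lemma}

\begin{proof}
We may assume that $\cN$ is connected. Suppose that a variable $s_e$ occurs for some $\kappa$. Let $j\ge1$ be its highest power occurring for any $\kappa$, and let $h(\kappa,s')$ be the coefficient of $s_e^j$. This is a polynomial in the other variables $s'$. Let $h_0$ be its homogeneous part of highest degree which does not vanish for all $\kappa$. Choose $\kappa^0$, and a vector $\alpha$ with positive entries, such that $h_0(\kappa^0,\alpha)\ne0$.

For an integer $M$ to be fixed below and $n\to\infty$, we choose lengths
\[
\ell_f=\alpha_fn+O(1)\quad(f\ne e),\qquad\ell_e=n^M+O(1),
\]
such that $(R^{\ell_f})_{f\in\cE}$ lies in a small fixed neighbourhood of $\kappa^0$. The corresponding values of $h$ are bounded away from zero.

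The segment $e$ lies on a directed cycle, so its indicator function $k$ is a flux. Consider
\[
q_n(z):=D_\cN\bigl((z^{k_f}Z^{\ell_f})_f\bigr).
\]
This is a polynomial of degree at most $u$, and $q_n(0)$ does not depend on $\ell_e$. There is $M_0$, independent of $M$, such that $q_n(0)$ and the coefficients of the lower powers of $s_e$ are $O(n^{M_0})$. For $M>M_0$ we obtain
\[
|q_n(1)|\ge cn^M,\qquad q_n(0)=o(|q_n(1)|).
\]
The error in Proposition~\ref{prp:long} tends to zero. Hence $d_\ell(1)\ne0$, and $\Omega(\ell)$ is a waveguide for large $n$.

Divide $q_n$ by its largest coefficient. A subsequence converges to a polynomial $q\ne0$ of degree at most $u$ with $q(0)=0$. So $q$ has at most $u-1$ zeros on the unit circle. By Hurwitz's theorem the same holds for $d_\ell$ if $n$ is large in the subsequence. This contradicts the minimality of $u$.
\end{proof}

\begin{proposition}\label{prp:model}
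For every connected network $\cN$, every flux $k$ and every $\kappa\in\T^\cE$, the function $D_\cN((z^{k_e}\kappa_e)_e)$ has a zero on the unit circle.
\end{proposition}

\begin{proof}
Otherwise its modulus on the circle is at least some $c>0$, uniformly for $\kappa$ in an open set $O\subset\T^\cE$. Let $\cN_q$ be the $q$-fold cyclic covering of $\cN$ defined by $k$, which is again a network. The Fourier transform on $\Z/q\Z$ gives
\[
\prod_{z^q=1}D_\cN\bigl((z^{k_e}\kappa_e\exp(s_eN))_e\bigr)=D_{\cN_q}\bigl((\kappa_e\exp(s_eN))_e\bigr),
\]
where the data on the right are lifted to $\cN_q$. For $\kappa\in O$, Lemma~\ref{lem:jordan} shows that the right hand side is a non-zero constant in $s$. Each factor on the left is a polynomial in $s$, and so it is constant as well. Since the roots of unity are dense in the circle,
\[
D_\cN\bigl((z^{k_e}\kappa_e\exp(s_eN))_e\bigr)=D_\cN\bigl((z^{k_e}\kappa_e)_e\bigr)\qquad(|z|=1,\ \kappa\in O).
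\]
Choose $\ell_e=n+O(1)$ with $(R^{\ell_e})_e\in O$. By Proposition~\ref{prp:long}, $\Omega(\ell)$ is a waveguide without modes for large $n$. This contradicts $u>0$.
\end{proof}

In the next two sections we construct a network which violates Proposition~\ref{prp:model}.

\section{Hyperbolic matrices in semigroups}\label{sec:semi}

A matrix is called \emph{hyperbolic} if it has no eigenvalue of modulus one. We always use the real Zariski topology, and we regard complex matrices as real matrices of twice the size. The Zariski closure of a semigroup of invertible matrices is a group.

\begin{proposition}\label{prp:hyp}
Let $\cS\subset\GL_m(\R)$ be a semigroup and let $\cG$ be its Zariski closure in $\GL_m(\R)$. If $\cG$ contains a hyperbolic matrix, then so does $\cS$.
\end{proposition}

\begin{proof}
Let $b\in\cS$ have the least number $\mu$ of eigenvalues of modulus one, and suppose $\mu>0$. Decompose $\R^m=W_+\oplus W_0\oplus W_-$ according to the eigenvalues of $b$ of modulus $>1$, $=1$ and $<1$, and write matrices in block form. On the Zariski open set $\cG':=\{g\in\cG:\det g_{++}\ne0\}$ define the Schur complement
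\[
X(g):=g_{00}-g_{0+}g_{++}^{-1}g_{+0}.
\]

\emph{Step 1: products of matrices $X(g)$ with $g\in\cS\cap\cG'$ have only eigenvalues of modulus one.}
Fix $g_1,\dots,g_l\in\cS\cap\cG'$ and put
\[
w_n:=g_1b^n\cdots g_lb^n\in\cS,\qquad Y_n:=X(g_1)b_{00}^n\cdots X(g_l)b_{00}^n.
\]
Let $\mu_+:=\dim W_+$. On the exterior algebra, the dominant spectral subspace of $b$ is $\bigwedge^{\mu_+}W_+\otimes\bigwedge W_0$. The compression of $\bigwedge g$ to this subspace is $\det(g_{++})\bigwedge X(g)$, by the formula for the minors of a Schur complement. Since $\det(1-zw)=\sum_j(-z)^j\tr\bigwedge^jw$, we obtain
\[
\det(1-zw_n)=c_n(-z)^{\mu_+}\bigl(\det(1-zY_n)+o(1)\bigr)
\]
with constants $c_n\ne0$, uniformly for $1/2\le|z|\le2$.

The left hand side has at least $\mu$ zeros on the unit circle. Divide $\det(1-zY_n)$ by its largest coefficient, which has modulus at least $1$. By Hurwitz's theorem, every limit is a polynomial of degree $\mu$ with all its zeros on the unit circle. It follows that $\limsup|\tr Y_n|\le\mu$ and $|\det Y_n|\to1$.

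Now $|\det Y_n|$ does not depend on $n$. Moreover $\tr Y_n=\sum_\zeta f_\zeta(n)\zeta^n$ for $n\ge0$, with finitely many polynomials $f_\zeta$ and numbers $|\zeta|=1$. As this sequence is bounded, the $f_\zeta$ are constant, so it returns arbitrarily close to its value at $n=0$. Thus $|\tr Y_0|\le\mu$ and $|\det Y_0|=1$. The same bounds hold for all powers of $Y_0$, and the claim follows.

\emph{Step 2: $X(g)$ has only eigenvalues of modulus one for all $g\in\cG'$.}
Choose a composition series of $W_0\otimes\C$ for the semigroup of Step~1. On each irreducible factor the traces are bounded. By Burnside's theorem the semigroup spans all endomorphisms of the factor, and therefore it is bounded there. Its determinants have modulus one, so its closure is a compact group, which preserves a positive Hermitian form. Preserving the series and these forms is a real algebraic condition on $X(g)$. It holds on the dense subset $\cS\cap\cG'$, hence on $\cG'$.

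\emph{Step 3.}
For $g\in\cG$ let $|g|$ be the factor of its real Jordan decomposition which is diagonalisable with positive eigenvalues. It lies in $\cG$ and belongs to an $\R$-split torus of $\cG$. The maximal $\R$-split tori of a real linear algebraic group are conjugate under its real points \cite[Theorem~15.14]{Bor}. So if $g\in\cG$ is hyperbolic, then a conjugate $g'\in\cG$ of $|g|$ commutes with $|b|$. The matrix $g'$ preserves $W_+$, $W_0$ and $W_-$. Hence $g'\in\cG'$, and $X(g')=g'_{00}$ is hyperbolic. This contradicts Step~2.
\end{proof}

\section{Chains of junctions}\label{sec:chain}

The next statement is purely finite-dimensional.

\begin{proposition}\label{prp:chain}
Let $J\in\GL(U\otimes\C^p)$, and let $R\in\GL(U)$ be such that $1-R$ is invertible. Then there are a connected network $\cN$, a flux $k$ and $\kappa_e\in\{1,R\}$ such that $D_\cN((z^{k_e}\kappa_e)_e)\ne0$ for all $|z|=1$.
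\end{proposition}

\begin{proof}
Let $\cG$ be the Zariski identity component of the Zariski closure of $\{J^n:n\ge1\}$, and let $\mathcal J$ be the set of those powers $J^n$, $n\ge1$, which lie in $\cG$. Then $\cG^m$ is irreducible, and $\mathcal J^m$ is Zariski dense in it. A property holds \emph{generically} if it holds on a non-empty Zariski open set. Since $\cG^m$ is a group, such a set is also dense in the Euclidean topology.

\emph{Step 1: chains.}
To $g\in\cG$ we associate a \emph{block} with amplitudes $\xi,\zeta\in U^p$ and equations
\[
\zeta=g\xi,\qquad\xi^i=R\zeta^i\quad(2\le i<p).
\]
Its input from the left is $\xi^0$ and its input from the right is $\xi^1$. Its output to the left is $\zeta^0$ and its output to the right is $R\zeta^1$. In a \emph{chain} of blocks, each output is the input of the neighbouring block on that side.

We call a word $w=(g_1,\dots,g_m)$ \emph{gapped} if the infinite periodic chain $\cdots www\cdots$ has no non-zero solution which is multiplied by a number of modulus one under the period shift. This means that a determinant, polynomial in $w$ and in the multiplier, has no zero on the unit circle. Hence the gapped words form a Euclidean open set.

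It suffices to find a gapped word with letters in $\mathcal J$. Indeed, $J^n$ is realised by $n$ junctions in series, with equally numbered ports joined by segments with $\kappa_e=1$. One period of the chain, closed up cyclically, is then a connected network. The multiplier corresponds to the flux $\pm1$ on the two segments which close it up.

\emph{Step 2: scattering data.}
Call a word \emph{regular} if the amplitudes in the finite chain $w$ are uniquely determined by its two outer inputs, $x$ from the left and $x'$ from the right. We then write its outputs as
\[
\tau_wx+r'_wx'\quad\text{(to the right)},\qquad r_wx+\tau'_wx'\quad\text{(to the left)}.
\]
The word $\mathbf 1=(1,\dots,1)$ is regular because $1-R$ is invertible, and it has $\tau=\tau'=0$, $r=1$, $r'=R$. So a generic word is regular, and the four matrices are rational in $w$. For the same reason $1-r'_vr_w$ is invertible for a generic pair of words $v,w$, and then
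\begin{equation}\label{eq:star}
\tau_{vw}=\tau_w(1-r'_vr_w)^{-1}\tau_v,\qquad\tau'_{vw}=\tau'_v(1-r_wr'_v)^{-1}\tau'_w.
\end{equation}
The generic ranks of $\tau_w$ and $\tau'_w$ are therefore non-increasing in the length of $w$. Fix $m$ so large that they have reached their final values $\nu$ and $\nu'$. From now on $v$ and $w$ denote words of length $m$.

\emph{Step 3: transfer matrices.}
For generic $w$ we can factor $\tau_w=\alpha_w\beta_w$ through $\C^\nu$ and $\tau'_w=\alpha'_w\beta'_w$ through $\C^{\nu'}$, rationally in $w$. For $\beta_w$ one may take $\nu$ generically independent rows of $\tau_w$, and similarly for $\beta'_w$.

In an infinite chain of such words $w_i$, with inputs $x_i$ and $x_i'$, put $\eta_i:=\beta_{w_i}x_i$ and $\eta'_i:=\beta'_{w_i}x'_i$. Between $v=w_i$ and $w=w_{i+1}$ the equations read
\[
x_{i+1}=\alpha_v\eta_i+r'_vx'_i,\qquad x'_i=r_wx_{i+1}+\alpha'_w\eta'_{i+1}.
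\]
For a generic pair $(v,w)$ they determine $x_{i+1}$ and $x_i'$ from $\eta_i$ and $\eta'_{i+1}$. The chain is thus equivalent to a system
\[
\eta_{i+1}=\hat\tau\eta_i+\hat r'\eta'_{i+1},\qquad\eta'_i=\hat r\eta_i+\hat\tau'\eta'_{i+1},
\]
where $\hat\tau=\beta_w(1-r'_vr_w)^{-1}\alpha_v$ and $\hat\tau'=\beta'_v(1-r_wr'_v)^{-1}\alpha'_w$. By~\eqref{eq:star}, $\tau_{vw}=\alpha_w\hat\tau\beta_v$. This matrix has rank $\nu$ generically, so $\hat\tau$ is invertible. The same holds for $\hat\tau'$. Hence the system can be written as
\[
(\eta_{i+1},\eta'_{i+1})=M(v,w)(\eta_i,\eta'_i),\qquad M(v,w)\in\GL_{\nu+\nu'}(\C),
\]
with $M$ rational on a non-empty Zariski open set $\mathcal O\subset\cG^m\times\cG^m$ on which all of the above conditions hold.

Let $\mathcal O_v$ be the set of $w$ with $(v,w)\in\mathcal O$ and $(w,v)\in\mathcal O$, and put $M_v(w):=M(w,v)M(v,w)$. For $w_1,\dots,w_l\in\mathcal O_v$ we conclude that
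\begin{equation}\label{eq:gapped}
vw_1vw_2\cdots vw_l\text{ is gapped}\iff M_v(w_l)\cdots M_v(w_1)\text{ is hyperbolic}.
\end{equation}
If $\nu+\nu'=0$, then the chain has no non-zero solution at all, and both sides are true.

\emph{Step 4: the invisible junction.}
The word $\mathbf 1$ transmits nothing. So the periodic chain of $v\mathbf 1$ splits into identical finite systems. Their determinant is a polynomial in $v$, which is non-zero at $v=\mathbf 1$ because $1-R$ is invertible. Hence $v\mathbf 1$ is gapped for generic $v$. Also $\mathcal O_v\ne\emptyset$ for generic $v$. We fix $v\in\mathcal J^m$ with both properties.

The word $vw$ is gapped for all $w$ in a Euclidean neighbourhood of $\mathbf 1$, and this neighbourhood meets $\mathcal O_v$. By~\eqref{eq:gapped}, the set $M_v(\mathcal O_v)$ contains a hyperbolic matrix. It lies in the Zariski closure of the semigroup generated by $M_v(\mathcal O_v\cap\mathcal J^m)$, since $\mathcal O_v\cap\mathcal J^m$ is dense in $\mathcal O_v$. By Proposition~\ref{prp:hyp}, this semigroup contains a hyperbolic matrix. Now~\eqref{eq:gapped} gives a gapped word with letters in $\mathcal J$.
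\end{proof}

\begin{theorem}\label{thm:nomodes}
Every pencil with $\sum_\gamma A_\gamma$ invertible has a waveguide without modes.
\end{theorem}

\begin{proof}
Suppose that the least number of modes is positive. The matrix $R$ of Section~\ref{sec:jordan} has the same eigenvalues as $Z$, so $1-R$ is invertible by Lemma~\ref{lem:real}. Then Proposition~\ref{prp:chain} contradicts Proposition~\ref{prp:model}.
\end{proof}

\section{Coverings with free covering group}\label{sec:cov}

In a waveguide without modes, distant junctions decouple. This allows us to pass from one cyclic covering to all coverings with a common fundamental domain.

\begin{proof}[Proof of Main Theorem B]
By Theorem~\ref{thm:nomodes} and Lemma~\ref{lem:prep} there is a prepared waveguide with $u=0$. Then $G(z)=a(z)^{-1}$. Choose $p\ge3$ as in~\eqref{eq:p}, and let $\Phi$ be the free product of two cyclic groups of order $p$, with generators $\sigma_1,\sigma_2$.

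In the ring $\Omega_n:=\wt\Omega/2n\Z$ we label the copies of $\varepsilon$ in the cells $0$ and $n$ by $\sigma_1$ and $\sigma_2$, and all other edges by $1$. The ring remains connected without these two edges. Hence $\hol\colon\Gamma_0\to\Phi$ is onto, where $\Gamma_0\le F$ is the stabiliser of a vertex.

Let $\rho$ be a unitary representation of $\Phi$. Then $A_{\Omega_n,\rho}=a(S)+\iota\mathbf V\iota^*$, where $S$ is the cyclic shift of the cells, $\iota$ is the inclusion of the cells $0$ and $n$, and $\mathbf V=V(\rho(\sigma_1))\oplus V(\rho(\sigma_2))$. Uniformly in $\rho$ we have
\[
Q:=1+\mathbf V\iota^*G(S)\iota=1+\mathbf VG_0+O(\theta^n).
\]
The spectrum of $\rho(\sigma_i)$ consists of $p$-th roots of unity. By the spectral theorem and~\eqref{eq:p}, the inverse of $1+\mathbf VG_0$ is bounded independently of $\rho$. We fix $n$ so large that the same holds for $Q$. Then
\[
A_{\Omega_n,\rho}^{-1}=G(S)-G(S)\,\iota\,Q^{-1}\mathbf V\iota^*G(S)
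\]
exists and is bounded independently of $\rho$.

The kernel $\Phi'$ of $\Phi\to(\Z/p\Z)^2$ is free of rank $(p-1)^2\ge2$. Let $\Gamma\le\Gamma_0$ be its preimage, and let $\varpi$ be the composition of $\hol$ with an epimorphism $\Phi'\to F$. A unitary representation of $F$ pulls back to $\Phi'$ and induces a unitary representation of $\Phi$. The assertion follows from~\eqref{eq:ind} and induction in stages.
\end{proof}

For a subgroup $K'\le F$ put $K:=\varpi^{-1}(K')$. The permutation representation on $\ell^2(K\backslash F)$ is induced from the representation of $\Gamma$ on $\ell^2(K'\backslash F)$ given by $\varpi$. Hence
\begin{equation}\label{eq:unif}
\|A_{K\backslash F}^{-1}\|\le c\qquad\text{whenever }\ker\varpi\le K\le\Gamma.
\end{equation}

\begin{proof}[Proof of Main Theorem A]
Assume~(1). Let $A$ be the direct sum of the pencils which Proposition~\ref{prp:red} associates to the points of $\Lambda$, and apply Main Theorem~B. Set $X':=X_\Gamma$ and $X'':=X_{\ker\varpi}$. By~\eqref{eq:unif} and Proposition~\ref{prp:red}, the resolvents at the points of $\Lambda$ are uniformly bounded on all intermediate coverings. This is~(3).

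Choosing a decreasing sequence of subgroups of finite index in $F$, we see that (3) implies~(2), and that the $X_n$ can be taken to form a tower. Finally, (2) implies~(1) because eigenfunctions lift to finite coverings.
\end{proof}

\begin{proof}[Proof of Main Theorem C]
The fundamental group of $X$ is free of rank at least two. We use the following facts, see \cite[Proposition~2.2]{JNS} and~\cite{PS,Bth}. There are entire functions $L_\gamma(s)$, with values in the trace class operators on a Bergman space and indexed by the free generators and their inverses, such that
\[
\det\Bigl(1-\sum_\gamma L_\gamma(s)\otimes\pi(\gamma)\Bigr)
\]
is the Selberg zeta function twisted by the finite-dimensional unitary representation $\pi$. For the permutation representation of a finite covering, it is the Selberg zeta function of the covering. Every resonance of a Schottky surface is a zero of its zeta function.

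Compose with an epimorphism $\pi_1(X)\to F$ to obtain pencils $A(s)$, and apply Main Theorem~B to $\bigoplus_{s\in\Lambda}A(s)$. Choose a decreasing sequence of subgroups $K_n$ of finite index between $\ker\varpi$ and $\Gamma$. For $s\in\Lambda$, the inverses of $A(s)_{K_n\backslash F}$ are bounded uniformly in $n$ by~\eqref{eq:unif}. Moreover
\[
\|A(s')_{K_n\backslash F}-A(s)_{K_n\backslash F}\|\le\sum_\gamma\|L_\gamma(s')-L_\gamma(s)\|.
\]
So these operators remain invertible on a neighbourhood of $\Lambda$ which does not depend on $n$, and the zeta functions have no zeros there.
\end{proof}

\section{Examples: coverings with prescribed gaps}\label{sec:ex}

\begin{example}[Hyperbolic surfaces]
The fundamental group of a closed orientable surface $X$ of genus at least two maps onto $F$. For any metric on $X$, the numbers gapped by finite coverings of $X$ are therefore exactly those which are not eigenvalues of $X$. In particular, every $\lambda>0$ is gapped for closed hyperbolic surfaces, unless it is an eigenvalue of all of them. For example, each hyperbolic surface which does not have the eigenvalue $1/4$ has a tower of coverings without spectrum in a fixed interval around $1/4$.
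\end{example}

\begin{example}[Hyperbolic $3$-manifolds]
By Agol's theorem \cite[Theorem~9.2]{Agol}, every closed hyperbolic $3$-manifold $X$ has a finite covering $X_1$ whose fundamental group maps onto $F$. Every finite set disjoint from the discrete set $\sigma(\Delta_{X_1})$ is then avoided uniformly by a tower of coverings of $X$.
\end{example}

\begin{example}[Graphs]
The hypothesis of Main Theorem~A holds for every graph with at least two independent cycles. Let $k\ge3$. The adjacency eigenvalues of the complete graph $K_{k+1}$ are $k$ and $-1$, so every finite set avoiding these two numbers is gapped by coverings of this single graph. The eigenvalues of $K_{k,k}$ are $0$ and $\pm k$. Together the two graphs show that each point of $[-k,k)$ is gapped for $k$-regular graphs, as was known from~\cite{KS,Mim}.
\end{example}

\begin{example}[Many gaps without changing the cell]
Let $X$ be a manifold or metric graph as in Main Theorem~A. Let $\Lambda$ contain one point between any two consecutive ones among the first $n+1$ distinct eigenvalues of $X$. An infinite cyclic covering $Y\to X'$ as in~(3) has no spectrum near $\Lambda$. By Floquet theory its spectrum contains $\sigma(\Delta_{X'})$, and hence $\sigma(\Delta_X)$. So $Y$ is a periodic space, locally isometric to $X$, with at least $n$ gaps separated by spectrum.
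\end{example}

\section{Outlook}

Our proof gives no bound on the degree of $X'$ or on the width of the gaps. It would be interesting to estimate both in terms of $\dist(\Lambda,\sigma(\Delta_X))$ and the size of the energies.

We have not treated the eigenvalues of $X$ itself. One may ask whether they can be removed by a non-amenable covering, as happens for the eigenvalue $0$. For general pencils this is impossible: $1-s_1$ is invertible in most unitary characters, but in no permutation representation. Some property of Laplacians, such as unique continuation, would have to enter. Nor do we exclude here that a positive number is an eigenvalue of every closed hyperbolic surface.

Finally, suppose that only a finite covering $X_1$ of $X$ has a fundamental group mapping onto $F$. Then our result leaves open the eigenvalues of $X_1$ which are not eigenvalues of $X$. This is the remaining case for coverings of a given hyperbolic $3$-manifold.

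\end{document}
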